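\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theoremi}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definitioni}[theoremi]{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\newcommand{\E}{\mathbb E_\infty}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\Sph}{\mathbf S}
\newcommand{\M}{\mathcal M^\heartsuit}
\newcommand{\MU}{\mathrm{MU}}
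\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\hT}{{\mathrm h\T}}
\newcommand{\tC}{{\mathrm tC_p}}
\newcommand{\pp}{\langle p\rangle}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\Nyg}{{\widehat{\mathcal N}}}

\title{Prisms for commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define prisms over the moduli stack of formal groups, construct their envelopes, and prove the analogue for ring spectra of the Bhatt--Scholze comparison between prisms and topological Hochschild homology. For a class of $\E$-rings containing $\Sph$, $\MU$, $\mathrm{ku}$, $\mathrm{ko}$, $\mathrm{tmf}$, $\mathrm{TMF}$ and the Lubin--Tate spectra, a purely algebraic site recovers the Nygaard-complete filtered prismatization. It also recovers the graded pieces of the motivic filtrations on $\THH$, $\TC^-$, $\TP$ and, in the connective case, $\TC$. As a consequence, these invariants of $R$ depend only on the comodule algebra $\MU_*R$ and the operation $\theta$ on the $p$-adic K-theory of $R$.
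\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The prismatic cohomology of an ordinary ring can be reached by two routes.
\begin{itemize}
\item The topological route of Bhatt--Morrow--Scholze \cite{BMS} extracts it from topological Hochschild homology. The even filtration of Hahn--Raksit--Wilson \cite{HRW} extends this to $\E$-rings $R$. Gregoric's even periodization \cite{Gre} turns the outcome into a formal stack $\Spec(R)^\Nyg$, the \textit{Nygaard-complete filtered prismatization}.
\item The algebraic route of Bhatt--Scholze \cite{BS} defines it as the cohomology of the site of \textit{prisms}. The agreement of the two routes is what lets one study topological cyclic homology by commutative algebra.
\end{itemize}
For ring spectra, only the first route has been available. Accordingly, \cite[Section 6.4]{Gre} presents its definition as provisional, and leaves open what an ``even periodic prism'' should be.

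In this paper we give a definition and prove the comparison theorem. The Frobenius lift of a $\delta$-ring is replaced by one that depends on a point of order $p$ of a formal group. The prismatic divisor is replaced by the locus where a marked point of that formal group has order $p$.

\subsection{Summary of results}

Fix a prime $p$. All rings and ring spectra are $p$-local. For a formal group with coordinate $T$, write $[p](T)=T\pp(T)$, and let $v_i$ be the coefficient of $T^{p^i}$ in $[p](T)$. A ring with a formal group is \textit{$v_1$-regular} if $(p,v_1)$ is a regular sequence on it.

\begin{definitioni}\label{Ddef}
A \textit{prism} is a ring $P$ with a formal group $G$, a point $t\in G(P)$, a ring map
\[
\phi:P\longrightarrow P\ps z/\pp(z),
\]
and an isogeny $h:G\to\phi^*G$ with kernel generated by $z$, such that:
\begin{enumerate}[label=(\roman*)]
\item $t$ is a nonzerodivisor, $P$ is $t$-adically complete, and $\bar P=P/t$ is $v_1$-regular;
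\item $(\phi,h)$ reduces to the Frobenius modulo $z$, depends only on the subgroup generated by $z$, and commutes with itself (see Definition \ref{frob});
\item $\phi(t)=h(t)$.
\end{enumerate}
\end{definitioni}

For the multiplicative group, the $p$-complete examples are $\delta$-algebras over $\Z_p\ps{q-1}$, with $t=q-1$ and prismatic ideal $\pp(t)=[p]_q$. In general, $G$ may have arbitrary and varying height.

\begin{definitioni}\label{Rdef}
An $\E$-ring $R$ is \textit{transversal} if $\MU_*R$ is even and $v_1$-regular, its cotangent complex over $\MU_*$ has Tor-amplitude in $[0,1]$, and one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $v_2$ is a nonzerodivisor on $\MU_*R/(p,v_1)$;
\item $v_2$ vanishes in $\MU_*R/(p,v_1)$, the ring $R$ is connective, and $\MU_*R$ is a polynomial $\Z_{(p)}$-algebra on generators of positive degree.
\end{enumerate}
\end{definitioni}

Case (a) includes $\Sph$, $\MU$, $\mathrm{MSU}$, $\KU$, $\mathrm{KO}$, $\mathrm{tmf}$, $\mathrm{TMF}$ and the Lubin--Tate spectra. Case (b) includes $\mathrm{ku}$, $\mathrm{ko}$ and the Adams summand $\ell$.

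Let $X_R$ be the stack, affine over the moduli stack $\M$ of formal groups, attached to the comodule algebra $\MU_*R$. In the language of \cite{Gre}, it is the classical stack underlying $\Spec(R)^{\mathrm{evp}}$. Power operations give $X_R$ a \textit{Frobenius structure}. To any stack $X$ with such a structure we attach a site $X_\triangle$ of prisms $P$ with a compatible map $\Spec\bar P\to X$. No spectra enter its definition. Let $\omega$ be the line bundle of invariant differentials of $G$.

\begin{theoremi}\label{TA}
Let $R$ be transversal and $X=X_R$. There are natural equivalences
\[
\Spec(R)^\Nyg\simeq\varinjlim_{P\in X_\triangle}\Spf(P)
\]
and, for all $n\in\Z$,
\begin{align*}
\gr^n_{\mathrm{mot}}\THH(R)&\simeq\RG(X_\triangle,\omega^n/t)[2n],\\
\gr^n_{\mathrm{mot}}\TC^-(R)&\simeq\RG(X_\triangle,\omega^n)[2n],\\
\gr^n_{\mathrm{mot}}\TP(R)&\simeq\RG(X_\triangle,\omega^n[1/t])[2n].
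\end{align*}
\end{theoremi}

The cyclotomic Frobenius is algebraic as well. It comes from an operation on the site that inverts $t$ and replaces the point $t$ by $[p](t)$. This leads to complexes $\Z_p(n)(X)$, functorial in $X$ and its Frobenius structure.

\begin{theoremi}\label{TB}
If $R$ is transversal and connective, there are natural equivalences
\[
\gr^n_{\mathrm{mot}}\TC(R)^\wedge_p\simeq\Z_p(n)(X_R)[2n].
\]
\end{theoremi}

A Frobenius structure on $X_R$ is determined by its restriction to the locus of height one. So all these invariants, whatever the height of $R$, use only one power operation.

\begin{theoremi}\label{TC}
Let $R$ and $R'$ be transversal. Let $\MU_*R\to\MU_*R'$ be a map of $\MU_*\MU$-comodule algebras such that the induced map $(\KU_0R)^\wedge_p\to(\KU_0R')^\wedge_p$ commutes with $\theta$. Then it functorially induces a map $\Spec(R')^\Nyg\to\Spec(R)^\Nyg$, and maps on $\gr^*_{\mathrm{mot}}$ of $\THH$, $\TC^-$ and $\TP$. If $R$ and $R'$ are connective, it also induces a map on $\gr^*_{\mathrm{mot}}\TC(-)^\wedge_p$.
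\end{theoremi}

The map is not assumed to come from a map of spectra. In particular, $\MU_*R$ and $\theta$ determine the $E_2$-page of the motivic spectral sequence for $\TC(R)^\wedge_p$.

The main work is Theorem \ref{envelope}, which constructs prismatic envelopes and shows that they are filtered forms of divided power algebras. On the height one locus this could be done with $\delta$-rings. Elsewhere, each new divided power requires a division by a series with constant term $v_1$. This series cuts out the locus where $z$ and a multiple of $t$ are independent $p$-torsion points. The commutation axiom in Definition \ref{Ddef} forces the numerator to vanish there.

Our results have two limits. They concern only the Nygaard-complete theory. They also exclude rings such as $\Z$, on which $(p,v_1)$ is not regular; for ordinary rings one has the prisms of \cite{BS}.

\subsection{Related work}

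Frobenius structures are a variant of known notions: the descent data for level structures of Ando--Hopkins--Strickland \cite{AHS}, the $D$-rings of Bisson--Joyal \cite{BJ}, and the Frobenius congruence of Rezk \cite{Rezk}. What is new is the marked point, the envelope theorem, and the comparison with $\THH$. The plan of computing a site by envelopes is that of \cite{BS}.

For the multiplicative group, $\delta$-envelopes that divide by $q-1$ go back to Pridham's work with $\Lambda$-rings \cite{Pri}. Wagner \cite{Wag}, building on work of Devalapurkar and Raksit, relates $\TC^-$ relative to $\mathrm{ku}$ to $q$-de Rham cohomology. Antieau--Krause--Nikolaus \cite{AKN} develop prismatic cohomology of ordinary rings relative to $\delta$-rings. Devalapurkar--Misterka \cite{DM} study de Rham complexes of affine space deformed by an arbitrary formal group law.

Prismatization stacks of ring spectra are also the subject of work in progress by Devalapurkar--Hahn--Raksit--Yuan, reported on in \cite{Dev} and \cite{Gre}; see also \cite{Cra}. As far as we know, those stacks are defined through $\THH$. We take the use of Wilson spaces from \cite{HRW}. Our test for integrality after inverting $p$ and $v_1$ separately is in the spirit of the Hattori--Stong theorem.

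\subsection{Notation and terminology}

Formal groups are commutative and one-dimensional. Over a ring they are assumed to admit a coordinate, and we identify points with their coordinates. Even periodic ring spectra are assumed to have a unit in degree $2$, which is harmless by \cite[Section 4.6]{Gre}. An \textit{adic} ring is complete and separated for a finitely generated ideal. Points of a formal group over it are topologically nilpotent.

A \textit{regular} element is a nonzerodivisor, and regular sequences may generate the unit ideal. A ring map is \textit{quasi-smooth} if it is flat and its cotangent complex is a flat module. A surjection with kernel $J$ is \textit{quasi-regular} if its cotangent complex is $N[1]$ with $N=J/J^2$ flat. In that case $\Sym^m N=J^m/J^{m+1}$ \cite{Qui70}. The motivic filtrations are the even filtrations of \cite{HRW}, also when $R$ is not connective.

We often use two elementary facts.
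\begin{enumerate}[label=(E\arabic*)]
\item In a complete filtered ring $S$, an element $a$ with regular initial form is regular. The ring $S/a$ is complete, and $\gr(S/a)$ is the quotient of $\gr S$ by that form. Likewise, if $z$ is regular and $S$ is $z$-adically separated, an element that is regular modulo $z$ is regular.
\item If $a$ and $b$ are regular, then $a$ is regular modulo $b$ if and only if $b$ is regular modulo $a$.
\end{enumerate}

\section{Frobenius structures}

\subsection{Quotients by points of order $p$}

Let $G$ be a formal group over an adic ring $S$. We say that $z\in G(S)$ \textit{has order $p$} if $\pp(z)=0$. The divisor formed by the $p$ multiples of $z$ is then the kernel of an isogeny $G\to G/z$. This isogeny is unique up to unique isomorphism and commutes with base change. In a suitable coordinate it is $\prod_{i=0}^{p-1}(T+_G[i]z)$; this is Lubin's construction \cite{Lub}, applied in the universal case. If $z=0$, then $p=0$ in $S$ and the isogeny is the relative Frobenius.

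For a ring $A$ with a formal group and an $A$-module $M$, put $M_{[p]}=M\ps z/\pp(z)$. Set
\[
\nu(z,T)=\prod_{i=1}^{p-1}(T+_G[i]z),\qquad e=e(z)=\nu(z,0).
\]
Thus $e$ is a unit times $z^{p-1}$. In the universal case, the points $[i]z$ for $0<i<p$ are roots of $\pp$ with regular differences. Hence there is a factorization
\begin{equation}\label{factor}
\pp(T)=\nu(z,T)\,\lambda(z,T)\qquad\text{in }A_{[p]}\ps T .
\end{equation}
Modulo $z$ we have $\lambda=[p](T)/T^p$ in $(A/p)\ps T$, which has constant term $v_1$. Setting $T=0$ gives $p=e\,\lambda(z,0)$.

\begin{definition}
A \textit{regular subgroup} of $G(S)$ is a homomorphism $\Lambda\to G(S)$ from a finite abelian $p$-group that sends nonzero elements to regular elements of $S$.
\end{definition}

If $z\in\Lambda$ generates a subgroup with $p$ elements, then $\pp(z)=0$. The product formula shows that $\Lambda/\langle z\rangle$ is a regular subgroup of $(G/z)(S)$.

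By a \textit{prestack over $\M$} we mean a set-valued functor $X(S,G)$ of a ring and a formal group over it. We extend it to adic rings by taking limits. For example, a ring $A$ with a formal group defines a prestack $\Spec A$. Its points are ring maps $A\to S$ together with an isomorphism of formal groups. If $A$ is adic, the continuous maps form $\Spf A$.

\begin{definition}\label{frob}
A \textit{Frobenius structure} on $X$ is a natural family of maps
\[
X(S,G)\to X(S,G/z),\qquad x\mapsto x/z,
\]
one for each point $z$ of order $p$, satisfying the following conditions.
\begin{enumerate}[label=(F\arabic*)]
\item If $z=0$, then $x/z$ is the pullback of $x$ along the Frobenius of $S$.
\item We have $x/[i]z=x/z$ for $i$ prime to $p$.
\item If $S$ is adic and $z,w$ is a basis of a regular subgroup $(\Z/p)^2$, then $(x/z)/w=(x/w)/z$.
\end{enumerate}
Here we identify quotients of $G$ with the same kernel. A \textit{Frobenius map} is a map commuting with these operations.
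\end{definition}

Fibre products of Frobenius maps inherit a Frobenius structure. So do open subfunctors, by (F1). The universal formal group $(S,G)\mapsto G(S)$ has one, given by taking images of points. An ideal is \textit{stable} if the closed subfunctor it defines is preserved by $x\mapsto x/z$.

\begin{remark}\label{universal}
By the Yoneda lemma, a Frobenius structure on $\Spec A$ is given by a ring map $\phi:A\to A_{[p]}$ and a homomorphism $h:G\to\phi^*G$ that is a unit multiple of $T\nu(z,T)$. Axiom (F1) says that $\phi(a)\equiv a^p$ and $h(T)\equiv T^p$ modulo $z$. Axiom (F2) says that both are \textit{invariant}, meaning fixed by the substitutions $z\mapsto[i]z$.

Suppose that $A$ is $v_1$-regular. By (E1), the ring
\[
A_{[p,p]}=A_{[p]}\ps w/\lambda(z,w)
\]
is $(z,w)$-adically complete, with graded ring $A/(p,v_1)[z,w]$. So $z,w$ is a basis of a regular subgroup, and by \eqref{factor} it is the universal one. Axiom (F3) is therefore equivalent to its single instance over $A_{[p,p]}$.
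\end{remark}

\begin{lemma}\label{JH}
Let $X$ have a Frobenius structure, let $x\in X(S,G)$, and let $\Lambda$ be a regular subgroup. The point $x/\Lambda$ obtained by successive quotients along a composition series of $\Lambda$ does not depend on the series.
\end{lemma}

\begin{proof}
Use induction on $|\Lambda|$. Two series with the same first term agree by (F2) and induction. If the first terms $C,C'$ differ, then by induction we may assume that both second terms are $C\oplus C'$ and that the series coincide from there on. Now apply (F3).
\end{proof}

\subsection{Frobenius structures from power operations}

The following is standard; compare \cite{Qui71} and \cite[Section 3]{AHS}.

\begin{prop}\label{power}
If $A$ is an even periodic $\E$-ring with $\pi_0A$ $v_1$-regular, then $\Spec\pi_0A$ has a natural Frobenius structure.
\end{prop}

\begin{proof}
The Gysin sequence and $v_1$-regularity give
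\[
A^0(BC_p)=\pi_0A\ps z/[p](z),\qquad A^0(BC_p^2)=\pi_0A\ps{z,w}/([p](z),[p](w)).
\]
The transfer ideal of the first ring is generated by $\pp(z)$. Modulo transfers, the total power operation $A^0(K)\to A^0(K\times BC_p)$ is a ring map, natural in the space $K$. For $K$ a point it gives $\phi$. For $K=\mathbf{CP}^\infty$ it gives a series $h$, which is a homomorphism by naturality. The power of a Thom class is a Thom class. So $h$ is, up to a unit, the Euler class $T\nu(z,T)$ of the tautological bundle tensored with the regular representation.

Restriction to the trivial group gives (F1), and the extension of the operation to $\Sigma_p$ gives (F2). The iterated operation is restricted from $\Sigma_{p^2}$ to $C_p\times C_p$. Exchanging the two factors is a conjugation in $\Sigma_{p^2}$, which gives (F3).
\end{proof}

\begin{cons}
Let $\MU_*R$ be even and $v_1$-regular, and fix an $\E$-structure on $\MUP$. The prestack $X_R$ is the coequalizer of
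\[
\Spec\pi_0(R\otimes\MUP\otimes\MUP)\rightrightarrows\Spec\pi_0(R\otimes\MUP),
\]
since these classify points of $X_R$ with two coordinates and with one. Both arrows are Frobenius maps. Hence $X_R$ has a Frobenius structure, natural in $R$. For even periodic $R$ it is that of Proposition \ref{power}.
\end{cons}

\section{Prisms and their envelopes}

This section and the next are purely algebraic.

\subsection{Transversal prisms}

\begin{definition}
A \textit{preprism} is a ring $E$ with a formal group and a point $t$ satisfying condition (i) of Definition \ref{Ddef}. It is \textit{transversal} if
\[
v_2\equiv t^a\mu\pmod{p,v_1}
\]
for some $a\in\{0,1\}$ and some $\mu\in E$ that is regular in $\bar E/(p,v_1)$. A \textit{prism} is a preprism $P$ with a Frobenius structure on $\Spf P$ for which $t$ is a Frobenius map to the universal formal group. Maps of prisms preserve all this structure.
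\end{definition}

By (E1), the rings $E_{[p]}$ and $E_{[p,p]}$ of a preprism are complete for $(t,z)$ and $(t,z,w)$. So Remark \ref{universal} also applies to $\Spf E$, and we recover Definition \ref{Ddef}. It also follows that the Frobenius structure of a prism extends from $\Spf P$ to $\Spec P$.

\begin{example}\label{trivial}
If $\Spec A$ has a Frobenius structure and $A$ is $v_1$-regular, then $A\ps t$ is a prism. Indeed, $\Spf A\ps t$ is the product of $\Spec A$ with the universal formal group. Maps of prisms $A\ps t\to Q$ are the same as Frobenius maps $\Spf Q\to\Spec A$.
\end{example}

In a preprism we use the notation
\[
t_k=[p^k](t),\qquad \nu_k=\nu(z,t_k),\qquad d_0=\lambda_0=t,
\]
\[
d_k=\pp(t_{k-1}),\qquad\lambda_k=\lambda(z,t_{k-1})\qquad(k\ge1).
\]
Thus $t_k=d_0d_1\cdots d_k$, and $d_k\equiv p$ modulo $t$ for $k\ge1$. In $E_{[p]}$ we have $d_{k+1}=\nu_k\lambda_{k+1}$. The substitution $z=t_k$ defines a map $E_{[p]}\to E/d_{k+1}$, which kills $\nu_k$.

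\begin{lemma}\label{reg}
Let $E$ be a preprism and $k\ge0$.
\begin{enumerate}[label=(\alph*)]
\item The element $t_k$ is regular in $E$, in $E/p$ and in $E/d_{k+1}$. An element of $E_{[p]}$ is regular if its image in $E/p$ divides a power of $t_k$.
\item Every invariant element of $E_{[p]}$ lies in $E+\nu_kE_{[p]}$. If it is divisible by $z$, then it is divisible by $e$.
\item Suppose $E$ is transversal. Then $t_k$ is regular in $E/(p,v_1)$. For $k\ge1$, the ring $E_{[p]}/\lambda_k$ is $(t,z)$-adically complete, and over it the points $z,t$ define a regular subgroup $\Z/p\times\Z/p^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The initial form of $t_k$ is $p^kt$ in $E$, and is a power of $v_1$ times $t^{p^k}$ in $E/p$. Both are regular. Since $d_{k+1}\equiv p$ modulo $t_k$, two applications of (E2) show that $t_k$ is regular modulo $d_{k+1}$. The last claim follows from (E1), as $E_{[p]}/z=E/p$.

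(b) The $(t,z)$-adic graded ring of $E_{[p]}$ is $(\bar E/p)[t,z]$. Invariant elements have initial forms in $(\bar E/p)[t,z^{p-1}]$. Both $\nu_k$ and $e$ are invariant, with initial form $-z^{p-1}$ plus a multiple of $t^{p-1}$. By successive approximation, every invariant element is a power series over $E$ in $\nu_k$, and also one in $e$. If the latter series is divisible by $z$, then its constant term is a multiple of $p=e\lambda(z,0)$.

(c) Modulo $p$ we can write
\[
[p](T)=v_1T^p\alpha(T)+v_2T^{p^2}\beta(T)+O(T^{p^3}),\qquad\alpha(0)=\beta(0)=1.
\]
By (E1), the ring $S=E_{[p]}/\lambda_k$ is complete with graded ring $\bar E/(p,v_1)[t,z]$. Let $C$ be either $E/(p,v_1)$ or $S/z$. In both cases $C$ is $t$-adically complete with graded ring $\bar E/(p,v_1)[t]$. Take any $j\ge0$ in the first case, and $0\le j<k-1$ in the second.

We claim that $v_1\in t_j^{p^3-p^2}C$. In the first case $v_1=0$. In the second, the relation $\lambda(0,t_{k-1})=0$ gives $v_1\in t_{k-1}^{p^2-p}C$, and $t_{k-1}\in t_j^pC$. Since $p^3-p^2+p\ge p^2+2$, the claim gives
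\[
t_{j+1}=t_j^{p^2}t^a(\mu+O(t))\qquad\text{in }C.
\]
Hence all the $t_j$ are regular in $E/(p,v_1)$, and $t_0,\dots,t_{k-1}$ are regular in $S/z$.

In $S$ we have $t_k=0$, because $\lambda_k$ divides $t_k$. If $p^k\nmid b$, then $[i]z+_G[b]t$ reduces modulo $z$ to a unit times some $t_j$ with $j<k$, and so is regular. The remaining nonzero points are unit multiples of $z$.
\end{proof}

\begin{cons}\label{Phi}
Let $P$ be a prism. Then $\phi(t_k)=h(t_k)$ is a unit times $t_k\nu_k$. Dividing consecutive terms gives
\begin{equation}\label{phid}
\phi(d_k)=\kappa_k\nu_k,
\end{equation}
where $\kappa_k$ is an invariant unit multiple of $\lambda_k$. So $\phi$, followed by the substitution $z=t_k$, induces a ring map $\sigma_k:P/d_k\to P/d_{k+1}$. Define
\[
\Phi_k:P\longrightarrow P/d_0\xrightarrow{\ \sigma_0\ }\cdots\xrightarrow{\ \sigma_{k-1}\ }P/d_k.
\]
Then $\Phi_k(t)=0$, and $\Phi_k(x)\equiv x^{p^k}$ modulo $t$.

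Let $y:P\to S$ be a point of $\Spf P$ at which $t$ generates a regular subgroup $\Z/p^k$. Then $y$ factors through $P/d_k$. Dividing first by $t_{k-1}$ and using induction on $k$, we find that, as ring maps,
\begin{equation}\label{quot}
y/\langle t\rangle=y\circ\Phi_k.
\end{equation}
\end{cons}

\subsection{The envelope theorem}

\begin{definition}
Let $P$ be a prism and $J$ a stable ideal containing $t$. The \textit{envelope} of $(P,J)$ is the initial prism $D$ under $P$ with $JD=tD$, if it exists.
\end{definition}

\begin{theorem}\label{envelope}
Let $P$ be a prism, $J\ni t$ a stable ideal, and $A=P/J$. Assume that:
\begin{enumerate}[label=(\roman*)]
\item $A$ is $v_1$-regular, and $\bar P\to A$ is quasi-regular with conormal module $N$;
\item $v_2\equiv t^a\mu$ modulo $(p,v_1)P$, with $a\in\{0,1\}$ and $\mu$ regular in $A/(p,v_1)$.
\end{enumerate}
Then the envelope $D$ exists and is transversal. The $A$-algebra $\bar D$ has an exhaustive increasing filtration whose graded ring is the divided power algebra $\Gamma_A(N)$. For $x\in J$, the element $x/t$ has symbol $x\in N$. In particular, $\bar D$ is faithfully flat over $A$.
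\end{theorem}

We prepare for the proof with three observations.

\subsubsection*{The ambient ring}
Let $D_0$ be the $t$-adic completion of $P[J/t]\subseteq P[1/t]$. The surjection $P\to A$ is quasi-regular, with conormal module an extension of $N$ by $A\cdot t$. We have $\bar D_0=\varinjlim J^m/J^{m+1}$, where the transition maps are multiplication by $t$. So the images $F_m$ of $J^m/t^m$ filter $\bar D_0$, with graded ring $\Sym_A(N)$.

For a preprism $E$, write $E_\Q=(E\otimes\Q)^\wedge_t$. It contains $E$ as a closed subring with the induced topology. Put $K=(D_0)_\Q$. The elements $d_k$ with $k\ge1$ are units in $K$. The ring $\bar K$ is filtered with graded ring $\Sym_A(N)\otimes\Q$, and we give its subrings the induced filtration $F_*$.

\subsubsection*{Divided powers}
Let $\Gamma^{[k]}\subseteq\Gamma_A(N)\subseteq\Sym_A(N)\otimes\Q$ be the subalgebra generated by the elements
\[
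x^{(j)}=x^{p^j}/p^{(p^j-1)/(p-1)}\qquad(x\in N,\ 0\le j\le k).
\]
These are unit multiples of the divided powers of order $p^j$. If $N$ is free on elements $x_i$, then $\Gamma^{[k]}$ is presented by the generators $x_i^{(j)}$ and the relations $(x_i^{(j)})^p=p\,x_i^{(j+1)}$ for $j<k$. The following facts are clear from this presentation, and extend to flat $N$ by Lazard's theorem. Put $q=p^{k+1}$.
\begin{enumerate}[label=(G\arabic*)]
\item The algebra $\Gamma^{[k]}$ is flat over $A$, and equals $\Gamma_A(N)$ in degrees less than $q$.
\item The algebra $\Gamma^{[k+1]}$ has a presentation with generators and relations in degrees at most $q$.
\item The map $x\mapsto x^{(k+1)}$ identifies $\Gamma^{[k+1]}_q/\Gamma^{[k]}_q$ with the base change of $N/p$ along the $q$-th power map of $A/p$.
\end{enumerate}

\subsubsection*{Cancellation}
Let $C$ be an $A$-algebra with an exhaustive increasing filtration with flat graded pieces. Let $F_mC_{[p]}$ be the image of $(F_mC)\ps z$. The quotient $C_{[p]}/F_mC_{[p]}$ is $M_{[p]}$ for the flat module $M=C/F_mC$, and its $z$-adic graded module is $(M/p)[z]$. Since $p=e\lambda(z,0)$ and $\lambda(0,0)=v_1$, we conclude that
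\begin{equation}\label{sat}
e\text{ and }p\text{ act injectively on }C_{[p]}/F_mC_{[p]}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{envelope}]
Put $D_{-1}=P$. We construct closed subrings $D_0\subseteq D_1\subseteq\cdots$ of $K$. For each $x\in J$ we also construct elements $n_k(x)\in D_{k-1}$ and $\gamma_k(x)=n_k(x)/d_k\in D_k$. They will have the following properties.
\begin{enumerate}[label=$(\arabic*)_k$]
\item The ring $D_k$ is the $t$-adic completion of $D_{k-1}[\gamma_k(x):x\in J]\subseteq D_{k-1}[1/d_k]$. The ring $\bar D_k$ embeds in $\bar K$ with graded ring $\Gamma^{[k]}$, and $\bar\gamma_k(x)\in F_{p^k}$ has symbol $x^{(k)}$.
\item We have $\epsilon_kn_k(x)=\Phi_k(x)$ in $D_{k-1}/d_k$. Here $\epsilon_0=1$, and for $k\ge1$ the element $\epsilon_k\in P/d_k$ is independent of $x$ and divides a power of $t_{k-1}$.
\item The map $\phi$ extends to a continuous invariant ring map $D_{k-1}\to(D_k)_{[p]}$, congruent to the Frobenius modulo $z$. For $k\ge1$, its reduction modulo $t$ preserves the filtrations.
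\end{enumerate}
For $k=0$ take $n_0(x)=x$. Suppose that $(1)_k$--$(3)_k$ hold. Then $\bar D_k$ is flat over $A$, so $D_k$ is a transversal preprism. By Lemma \ref{reg}(a), the elements $\kappa_k$ and $\nu_k$ are regular in $(D_k)_{[p]}$ and in $D_k/p$. In Steps 1--3 we fix $x\in J$ and drop it from the notation.

\medskip\noindent\textit{Step 1: $\phi(n_k)=\kappa_km$ for some $m\in(D_k)_{[p]}$.}
For $k=0$, stability says that $\phi(x)$ is represented by a series with coefficients in $J$. So $m$ exists, and moreover $\bar m\in F_1$.

Let $k\ge1$, and let $y$ be the tautological point $P\to S=(D_k)_{[p]}/\lambda_k$. By Lemma \ref{reg}(c), the points $z$ and $t$ define a regular subgroup $\Lambda=\Z/p\times\Z/p^k$ over $S$. By Lemma \ref{JH} we may compute $y/\Lambda$ in two ways.

First divide by $\langle t\rangle$. The point $y/\langle t\rangle=y\circ\Phi_k$ kills $J$, because by $(2)_k$ the image $\Phi_k(J)$ vanishes in $D_k/d_k$. Since $J$ is stable, $y/\Lambda$ kills $J$ as well. Dividing first by $z$ instead, \eqref{quot} gives $y/\Lambda=\phi\circ\Phi_k$. Here $\phi$ induces a map $D_{k-1}/d_k\to S$, by \eqref{phid}. Therefore
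\[
\phi(\epsilon_k)\,\phi(n_k)=0\qquad\text{in }S.
\]
The element $\phi(\epsilon_k)$ divides a power of $\prod_i(t_{k-1}+_G[i]z)$, which is regular in $S$. Hence $\phi(n_k)=0$ in $S$, as claimed.

\medskip\noindent\textit{Step 2: the next generator.}
The element $m$ is invariant. Modulo $z$ we have
\[
\kappa_km\equiv n_k^p=d_k^p\gamma_k^p\equiv\kappa_k\nu_k\gamma_k^p.
\]
So $m-\nu_k\gamma_k^p$ is divisible by $z$. Applying both parts of Lemma \ref{reg}(b), we can write
\begin{equation}\label{key}
m=\nu_k(\gamma_k^p+er)-e\,n_{k+1},\qquad r\in(D_k)_{[p]},\quad n_{k+1}\in D_k.
\end{equation}
Since $d_{k+1}=\nu_k\lambda_{k+1}$, we may change $n_{k+1}$ by any multiple of $d_{k+1}$ if we adjust $r$.

Apply $\phi$ to $(2)_k$ and substitute $z=t_k$. By \eqref{key} this gives the identity in $(2)_{k+1}$, with
\[
\epsilon_{k+1}=-\sigma_k(\epsilon_k)\cdot(\kappa_ke)|_{z=t_k}.
\]
This divides a power of $t_k$. Indeed, $e(t_k)$ is a unit times $t_k^{p-1}$, and in $P_{[p]}$ both $\kappa_k$ and, for $k\ge1$, $\phi(t_{k-1})$ divide $t_k$.

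\medskip\noindent\textit{Step 3: its symbol.}
Modulo $t$ we have $\nu_k=e$, so \eqref{key} reads $\bar m=eb$ with
\[
b=\bar\gamma_k^p+e\bar r-\bar n_{k+1}.
\]
We claim that $b\in F_{p^k}(\bar D_k)_{[p]}$. For $k=0$ this follows from $\bar m\in F_1$ and \eqref{sat}. For $k\ge1$, reducing \eqref{phid} gives $\bar\kappa_ke=p$, so $pb=\phi(\bar n_k)$. As $\bar n_k=p\bar\gamma_k$ lies in $F_{p^k}\bar D_{k-1}$, the claim follows from $(3)_k$ and \eqref{sat}.

Setting $z=0$, we get $\bar n_{k+1}\in\bar\gamma_k^p+F_{p^k}\bar D_k+p\bar D_k$. After changing $n_{k+1}$ by a multiple of $d_{k+1}$, we have $\bar n_{k+1}\in\bar\gamma_k^p+F_{p^k}\bar D_k$. Put $\gamma_{k+1}=n_{k+1}/d_{k+1}\in K$. Its reduction lies in $F_q\bar K$, where $q=p^{k+1}$, and has symbol $x^{(k+1)}$.

\medskip\noindent\textit{Step 4: proof of $(1)_{k+1}$.}
Let $E=D_k[\gamma_{k+1}(x):x\in J]\subseteq K$. Give $E/t$ the multiplicative filtration generated by that of $\bar D_k$ and by the $\gamma_{k+1}(x)$ in degree $q$. Let $H$ be its graded ring. By Step 3 we have maps
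\[
\Gamma^{[k]}\hookrightarrow H\twoheadrightarrow\Gamma^{[k+1]},
\]
and they are bijective in degrees less than $q$.

By Lemma \ref{reg}(a), $\epsilon_{k+1}$ is regular in $D_k/d_{k+1}$. So by $(2)_{k+1}$, the map $n_{k+1}:J\to D_k/d_{k+1}$ is additive and $\Phi_{k+1}$-semilinear, and it kills $t$. For $c\in P$, let $c'\in P$ lift $\Phi_{k+1}(c)$. Then the elements
\[
\gamma_{k+1}(x+x')-\gamma_{k+1}(x)-\gamma_{k+1}(x'),\qquad
\gamma_{k+1}(cx)-c'\gamma_{k+1}(x),\qquad\gamma_{k+1}(t)
\]
lie in $D_k$. Their reductions lie in $\bar D_k\cap F_q\bar K=F_q\bar D_k$. Also $p\bar\gamma_{k+1}(x)=\bar n_{k+1}(x)\in F_q\bar D_k$, and $c'\equiv c^q$ modulo $(p,t)$.

It follows that $x\mapsto\gamma_{k+1}(x)$ exhibits $H_q/\Gamma^{[k]}_q$ as a quotient of the module described in (G3). Hence $H\to\Gamma^{[k+1]}$ is bijective in degree $q$ too. As $H$ is generated in degrees at most $q$, (G2) shows that $H=\Gamma^{[k+1]}$. So $E/t$ embeds in $\bar K$ with the induced filtration. The completion $D_{k+1}$ of $E$ is then a closed subring of $K$ satisfying $(1)_{k+1}$.

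\medskip\noindent\textit{Step 5: proof of $(3)_{k+1}$.}
In $(D_{k+1})_{[p]}$ we have $n_{k+1}=\nu_k\lambda_{k+1}\gamma_{k+1}$. So \eqref{phid} and \eqref{key} give
\[
\phi(n_k)=\phi(d_k)\cdot\big(\gamma_k^p+e(r-\lambda_{k+1}\gamma_{k+1})\big).
\]
The element $\phi(d_k)$ is regular in this ring. Hence $\phi$ extends uniquely to $D_{k-1}[\gamma_k(x):x\in J]$, with
\[
\phi(\gamma_k)=\gamma_k^p+e(r-\lambda_{k+1}\gamma_{k+1}).
\]
Since $t$ divides $\phi(t)$, it extends continuously to $D_k$. It is invariant by uniqueness, and it reduces to the Frobenius modulo $z$. Modulo $t$ we have $\phi(\gamma_k)=b\in F_{p^k}$. The filtration of $\bar D_k$ is generated by $A$ in degree $0$ and the $\bar\gamma_j(x)$ in degree $p^j$, so $\phi$ preserves it. This completes the induction.

\medskip\noindent\textit{Step 6: the limit is a prism.}
Let $D$ be the $t$-adic completion of $\bigcup_kD_k$. It is a transversal preprism with $\gr\bar D=\Gamma_A(N)$. We have a map $\phi:D\to D_{[p]}$, and we keep the isogeny $h$ of $P$. Only (F3) remains to be checked.

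By Remark \ref{universal}, we must show that two continuous ring maps $D\to D_{[p,p]}$ agree; the corresponding identity of isogenies already holds over $P$. The two maps agree on $P$. They send $d_k$ to an element congruent to $d_k^{p^2}$ modulo $(z,w)$, and this element is regular by Lemma \ref{reg}(c) and (E1). By $(1)_k$, agreement on $D_{k-1}$ therefore implies agreement on $D_k$.

\medskip\noindent\textit{Step 7: the universal property.}
Let $Q$ be a prism under $P$ with $JQ=tQ$. There is a unique continuous $P$-algebra map $f:K\to Q_\Q$, and $f(D_0)\subseteq Q$. Suppose that $f(D_k)\subseteq Q$ and that $f$ commutes with $\phi$ on $D_{k-1}$. In $Q_{[p]}$ we then have
\[
\kappa_kf(m)=\phi(f(n_k))=\kappa_k\nu_k\,\phi(f(\gamma_k)).
\]
Cancel $\kappa_k$, substitute $z=t_k$, and use \eqref{key}. This gives $e(t_k)f(n_{k+1})=0$ in $Q/d_{k+1}$. By Lemma \ref{reg}(a), $f(n_{k+1})\in d_{k+1}Q$. Hence $f(D_{k+1})\subseteq Q$. Since $\phi(d_k)$ is regular in $Q_{[p]}$, the map $f$ commutes with $\phi$ on $D_k$.

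By induction we obtain a map of prisms $D\to Q$. It is unique, because the $d_k$ are regular in $Q$.
\end{proof}

\section{The prismatic site}

In this section, $X$ is affine over $\M$ and has a Frobenius structure.

\subsection{Computing cohomology by envelopes}

A \textit{prism over $X$} is a prism $P$ with a Frobenius map $\Spec\bar P\to X$. A map $P\to P'$ is a \textit{cover} if $\bar P\to\bar P'$ is faithfully flat. The maps $P/t^m\to P'/t^m$ are then faithfully flat too. So covers are stable under pushout, which is given by the completed tensor product. If $P\to P'$ is a cover and $P$ is transversal, then so is $P'$.

\begin{definition}
The \textit{prismatic site} $X_\triangle$ consists of those prisms over $X$ that have a cover receiving a map from a transversal prism over $X$. For a sheaf $\mathcal F$ we put $\RG(X_\triangle,\mathcal F)=\varprojlim_P\mathcal F(P)$, with the limit taken in the derived sense.
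\end{definition}

As usual, we bound the size of the rings by a sufficiently large cardinal. By faithfully flat descent, $\omega^n/t$ and $\omega^n$ are sheaves with values in the derived $\infty$-category. So is $\omega^n[1/t]$, because localization preserves the exactness of \v Cech complexes.

\begin{definition}
A \textit{presentation} of $X$ is a diagram of Frobenius maps $X\leftarrow Z\to Y$ in which $Z$ and $Y$ are affine schemes, $Z\to X$ is quasi-smooth and faithfully flat, $Y\to\M$ is quasi-smooth, and $Z\to Y$ is a quasi-regular closed immersion.
\end{definition}

Let $Z^\bullet$ and $Y^\bullet$ be the \v Cech nerves of $Z\to X$ and $Y\to\M$. Each $Z^j\to Y^j$ is a closed immersion, because $X$ is affine over $\M$. It is quasi-regular, because $L_{Z^j/\M}$ has Tor-amplitude in $[0,1]$. Write $D^j$ for the envelope of $\mathcal O(Y^j)\ps t$ along the kernel of its map to $\mathcal O(Z^j)$.

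\begin{prop}\label{cech}
Suppose that the envelopes $D^j$ exist and are transversal. Let $\mathcal C\subseteq X_\triangle$ be a full subcategory that contains them and is closed under passage to covers. Then every sheaf $\mathcal F$ on $\mathcal C$ with values in a complete $\infty$-category satisfies
\[
\varprojlim_{P\in\mathcal C}\mathcal F(P)\simeq\Tot\mathcal F(D^\bullet).
\]
\end{prop}

By Theorem \ref{envelope}, the hypothesis is automatic if $(p,v_1,v_2)$ is regular on $X$. The proposition shows that one could compute with transversal prisms alone. The other objects of $X_\triangle$ are needed for the Frobenius.

\begin{proof}
Let $Q$ be a prism with structure map $x:\Spec\bar Q\to X$. By Example \ref{trivial}, a map $D^j\to Q$ over $X$ is a $(j+1)$-tuple of Frobenius maps $\Spf Q\to Y$, each restricting on $\Spec\bar Q$ to a point of $Z$ over $x$. So $D^j$ is the coproduct of $j+1$ copies of $D^0$. It remains to show that every object has a cover receiving a map from $D^0$. It suffices to do this for a transversal prism $P$.

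The product $\Spf P\times_{\M}Y$ is $\Spf P'$ for a prism $P'$, because $Y$ is flat over $\M$. The closed subscheme
\[
\Spec A=\Spec\bar P\times_XZ\subseteq\Spec\bar P'
\]
is stable. Both $A$ and $\bar P'$ are quasi-smooth over $\bar P$, so $\bar P'\to A$ is quasi-regular. Since $A$ is flat over $\bar P$, the other hypotheses of Theorem \ref{envelope} hold. The resulting envelope $E$ receives a map from $D^0$ over $X$. It is a cover of $P$, because $\bar P\to A$ and $A\to\bar E$ are faithfully flat.
\end{proof}

\subsection{The Frobenius and syntomic cohomology}

\begin{cons}\label{twist}
Let $P$ be a transversal prism over $X$. Let $P^\varphi$ be the $d_1$-adic completion of $P[1/t]$, with the formal group $G$ and the marked point $t_1=td_1$. Its reduction is $C=P[1/t]/d_1$. Substituting $z=t$ in $h$ gives a homomorphism $G\to\Phi_1^*G$ over $P/d_1$. Its derivative is a unit times $t^{p-1}$, so it is an isomorphism over $C$. Together with $\Phi_1$, this defines maps over $\M$
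\[
\Spec C\longrightarrow\Spec\bar P\longrightarrow X.
\]
\end{cons}

\begin{lemma}\label{twistprism}
With this structure, $P^\varphi$ is a prism over $X$.
\end{lemma}

\begin{proof}
By Lemma \ref{reg}, $d_1$ is regular in $P$, in $P/p$ and in $P/(p,v_1)$. By (E2), the ring $C$ is $v_1$-regular. The Frobenius structure on $\Spec P$ restricts to $\Spec P[1/t]$. Since $\phi(t_1)=h(t_1)$, it restricts further to $\Spf P^\varphi$, and $P^\varphi$ is a prism.

It remains to see that $\Spec C\to\Spec\bar P$ is a Frobenius map. Let $y$ be the tautological point of $\Spf P$ over $P_{[p]}/\lambda_1$. Lemma \ref{reg}(c) and (F3) give $(y/z)/t=(y/t)/z$. This is an identity of ring maps out of $\bar P$, together with an identity of power series. In $C_{[p]}$ the element $\nu_0$ is a unit and $\nu_0\lambda_1=d_1=0$. So we can transport both identities along $P_{[p]}/\lambda_1\to C_{[p]}$. There they say exactly that $\Spec C\to\Spec\bar P$ commutes with division by the universal point $z$.
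\end{proof}

\begin{definition}
Let $X^\varphi_\triangle$ be the category of transversal prisms $P$ over $X$ with $P^\varphi\in X_\triangle$. There are two maps
\[
\mathrm{can},\ \varphi:\ \varprojlim_{P\in X_\triangle}\omega^n(P)\longrightarrow\varprojlim_{P\in X^\varphi_\triangle}\omega^n(P^\varphi).
\]
The first evaluates a section on $P$ and applies the ring map $P\to P^\varphi$. The second evaluates it on the object $P^\varphi$. We define
\[
\Z_p(n)(X)=\fib(\varphi-\mathrm{can})^\wedge_p.
\]
\end{definition}

All of this is functorial for Frobenius maps. The category $X^\varphi_\triangle$ is closed under passage to covers. The functor $P\mapsto\omega^n(P^\varphi)$ is a sheaf on it, being the derived $d_1$-adic completion of $\omega^n[1/t]$.

\section{Comparison with topological Hochschild homology}

\subsection{Relative $\TC^-$ as an envelope}

\begin{cons}\label{PB}
Let $B$ be an even periodic $\E$-ring with an action of the circle $\T$, such that $\pi_0B$ is $v_1$-regular. Put $A=B^\hT$ and $P_B=\pi_0A$. The map $A\to B$ is equivariant for the trivial action on $A$, so it induces a map of $\E$-$A$-algebras $A^{B\T}\to A$. This is a point $t$ of the formal group of $A$. The homotopy fixed point spectral sequence degenerates, so $P_B$ is a preprism with $\bar P_B=\pi_0B$. Naturality of power operations along $A^{B\T}\to A$ gives $\phi(t)=h(t)$. Hence $P_B$ is a prism. If $B$ is a $\THH(R)$-algebra, then the map $R\to B$ makes $P_B$ a prism over $X_R$.
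\end{cons}

The next lemma is well known; compare \cite[Section 4.2]{HRW} and \cite[Appendix A]{HW}.

\begin{lemma}\label{HKR}
Let $W\to V$ be a map of even $\E$-rings that induces a quasi-regular surjection on homotopy rings, with kernel $I$ and conormal module $N$. Then $\THH(V/W)$ is even, and its homotopy ring has a natural exhaustive increasing filtration with graded ring $\Gamma_{\pi_*V}(\Sigma^2N)$. Each $x\in I$ is divisible by $t$ in $\pi_*\TC^-(V/W)$, and the reduction of $x/t$ lies in $F_1$ with symbol $\pm x$.
\end{lemma}

\begin{proof}
Filter $W$ and $V$ by their Whitehead towers. The resulting filtration of $\THH(V/W)$ is complete and exhaustive. Its graded object is the derived Hochschild homology of $\pi_*V$ over $\pi_*W$. This has homotopy ring $\Gamma(\Sigma^2N)$, which is even. So the spectral sequence degenerates.

Let $\mathcal I$ be the fibre of $W\to V$. The equivariant map $\mathcal I\to\THH(V/W)$ has a canonical nonequivariant nullhomotopy. It therefore extends over the cofibre $S^{\mathbf C}\otimes\mathcal I$ of $\T_+\otimes\mathcal I\to\mathcal I$. By the Thom isomorphism, $x$ is $t$ times a class whose reduction is the double suspension $\sigma^2x$. The same construction in filtered spectra identifies its symbol with $\pm x$ in $\mathrm{HH}_2=N$.
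\end{proof}

\begin{theorem}\label{relative}
In Lemma \ref{HKR}, suppose that $W$ and $V$ are even periodic and $v_1$-regular. Then $\pi_0\TC^-(V/W)$ is the envelope of $P=\pi_0W\ps t$ along $J=\ker(P\to\pi_0V)$.
\end{theorem}

\begin{proof}
By Lemma \ref{HKR} and Construction \ref{PB}, $E=\pi_0\TC^-(V/W)$ is a prism under $P$ with $JE=tE$. Modulo $t$, the map $P[J/t]\to E$ is filtered, and up to sign it induces $\Sym(N)\to\Gamma(N)$ on graded rings. Hence $E_\Q=K$, in the notation of Section 3.2.

For a prism $Q$, write $Q_v$ for the prism $Q[1/v_1]^\wedge_t$. Theorem \ref{envelope} applies to $(P_v,JP_v)$, since its hypothesis (ii) is then vacuous. The map from this envelope to $E_v$ is an isomorphism. Indeed, modulo $t$ it is an inclusion of subrings of $\bar K[1/v_1]$ with the same graded ring.

Now let $Q$ be any prism under $P$ with $JQ=tQ$. We obtain maps $E\to E_\Q\to Q_\Q$ and $E\to E_v\to Q_v$. They agree in $(Q_v)_\Q$, because a continuous $P$-algebra map from $K$ to this ring is unique. Since $(p,v_1)$ is regular on each $Q/t^m$, we have
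\[
Q=Q_\Q\times_{(Q_v)_\Q}Q_v.
\]
This gives a map $E\to Q$. It commutes with $\phi$ because $Q_{[p]}\to(Q_v)_{[p]}$ is injective, as one sees on graded rings. It is unique because $Q\to Q_\Q$ is injective.
\end{proof}

\subsection{The absolute comparison}

Recall from \cite{HRW} that a map $A\to B$ of $\E$-rings is \textit{eff} if, for every even $A$-algebra $C$, the ring $C\otimes_AB$ is even and its homotopy ring is faithfully flat over $\pi_*C$.

Let $\THH(R)\to B^0$ be an equivariant eff map with even periodic target and \v Cech nerve $B^\bullet$. By \cite[Corollary 2.2.17]{HRW}, the motivic filtrations on $\THH(R)$, $\TC^-(R)$ and $\TP(R)$ are the totalizations of the double-speed Whitehead filtrations of $B^\bullet$, $(B^\bullet)^\hT$ and $(B^\bullet)^{\mathrm t\T}$. By \cite[Sections 6.2--6.4]{Gre}, the stack $\Spec(R)^\Nyg$ is the colimit of $\Spf\pi_0(B^\bullet)^\hT$.

From now on $R$ is transversal and $X=X_R$.

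\begin{prop}\label{cover}
There are a presentation of $X$ and an equivariant eff map $\THH(R)\to B^0$, with even periodic target, such that the envelopes $D^j$ exist and $D^\bullet=P_{B^\bullet}$.
\end{prop}

\begin{proof}
Let $U=\MUP\otimes\Sph[u^{\pm1}]$ and
\[
V=(R\otimes U)\big[(u-x)^{-1}:x\in\pi_0(R\otimes\MUP)\big].
\]
We have inverted only monic polynomials in $u$. So $Z=\Spec\pi_0V\to X$ is quasi-smooth and faithfully flat. The ring $\pi_0V$ is generated by its units, since $x=u-(u-x)$.

Each unit is a map $\Sph\to\mathrm{gl}_1V$. It extends over the integral spectrum $\MU$, which has only even cells, because $\mathrm{gl}_1V$ is even. This gives an $\E$-map $\Sph[\Omega^\infty\MU]\to V$ hitting that unit. Let $W$ be the tensor product of $U$ with one copy of $\Sph[\Omega^\infty\MU]$ for each unit. Then $W\to V$ is surjective on $\pi_0$.

By Wilson's theorem \cite{Wil,RW}, the homology of the identity component of $\Omega^\infty\MU$ is polynomial on even generators. So $\pi_*W$ is a polynomial $\pi_*U$-algebra on even generators, some of them inverted. Hence $Y=\Spec\pi_0W$ is quasi-smooth over $\M$. The closed immersion $Z\to Y$ is quasi-regular by our assumption on the cotangent complex of $\MU_*R$. This is the presentation.

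Put $B^0=\THH(V/W)$. Then $B^j=\THH(V^{\otimes_R(j+1)}/W^{\otimes(j+1)})$, and the two tensor powers have $\pi_0$ equal to $\mathcal O(Z^j)$ and $\mathcal O(Y^j)$. So $P_{B^\bullet}=D^\bullet$ by Theorem \ref{relative}.

It remains to show that $\THH(R)\to\THH(V/U)\to\THH(V/W)$ is eff. The base change of the first map to an even ring $C$ is $C\to(C\otimes U)[(u-x)^{-1}]$, which is faithfully flat on homotopy. The second map is a base change of $\THH(W/U)\to W$, and for this we argue as in \cite[Section 4.2]{HRW}. The ring $\pi_*\THH(W/U)$ is exterior over $\pi_*W$ on odd classes. For an even $\THH(W/U)$-algebra $C$, the K\"unneth spectral sequence for $C\otimes_{\THH(W/U)}W$ thus begins with a divided power algebra over $\pi_*C$ on even classes. It degenerates, and its abutment is faithfully flat over $\pi_*C$.
\end{proof}

Transversality makes sense for graded rings. Call an even $\E$-ring $B$ with circle action transversal if $\pi_*B^\hT$ is. When $a=1$, the element $\mu$ is unique modulo $(p,v_1)$. So for either value of $a$, the condition can be checked after a faithfully flat extension of $\pi_*B$.

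\begin{prop}\label{trans}
If $\THH(R)\to B$ is an equivariant eff map with even target, then $B$ is transversal. In particular, the prisms $D^j$ are transversal.
\end{prop}

\begin{proof}
Any two such covers have a common faithfully flat extension, so it suffices to treat one. In case (a) of Definition \ref{Rdef} take $B^0$, whose homotopy is flat over $X$ by Lemma \ref{HKR}.

In case (b), put $A=\MU_*R$. By \cite[Sections 3.1 and 4.2]{HRW}, there is a map of $\E$-$\MU$-algebras $W\to R\otimes\MU$, surjective on homotopy, with $\pi_*W$ polynomial over $\MU_*$ on generators of positive even degree. Moreover, the maps
\[
\THH(R)\to B=\THH(R\otimes\MU/W),\qquad\THH(\F_p)\to B'=\THH(\F_p/W)
\]
are eff. Let $\mathfrak m=\ker(\pi_*W\to\F_p)$, and let $N$ be the conormal module of $\pi_*W\to A$. Since $A$ is polynomial, $N\otimes_A\F_p\to\mathfrak m/\mathfrak m^2$ is injective. By Lemma \ref{HKR}, so is $\pi_*B\otimes_A\F_p\to\pi_*B'$.

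Choose an element $x=v_2-cv_1-c'p$ in the kernel of $\pi_*W\to A$, with $c$ and $c'$ homogeneous of positive degree. Put $\mu=x/t$. Its image in $\pi_*B'$ is nonzero, since its symbol is $\pm v_2\in\mathfrak m/\mathfrak m^2$. The class of $\mu$ in $\pi_*B/(p,v_1)$ does not depend on the complex orientation, because $v_2$ is invariant modulo $(p,v_1)$. So its two images in $\pi_*(B\otimes_{\THH(R)}B)/(p,v_1)$ agree.

By faithfully flat descent, the image of $\mu$ in $\pi_*B'$ therefore comes from $\pi_*\THH(\F_p)$. This ring is a domain by B\"okstedt's theorem, and $\pi_*B'$ is flat over it. So $\mu$ is regular in $\pi_*B'$, and hence in $\pi_*B\otimes_A\F_p$. Filtering $A/(p,v_1)$ by degree and using that $\pi_*B$ is flat over $A$, we conclude that $\mu$ is regular in $\pi_*B/(p,v_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
Let $\mathcal B$ be the $\infty$-category of even $\T$-equivariant $\E$-algebras $B$ over $\THH(R)$ with $\pi_*B$ $v_1$-regular. For periodic $B\in\mathcal B$, the map $B\to B\otimes_{\THH(R)}B^0$ gives a cover of $P_B$ receiving a map from $D^0$. So $P_B\in X_\triangle$.

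Restriction along $B\mapsto P_B$ gives comparison maps, natural in $R$. Both sides are computed by $D^\bullet=P_{B^\bullet}$: the algebraic side by Propositions \ref{cech}, \ref{cover} and \ref{trans}, and the topological side by eff descent. For the statement about stacks, apply Proposition \ref{cech} to $P\mapsto\Spf P$, viewed as a sheaf with values in the opposite of the $\infty$-category of fpqc stacks. For the other statements, use
\[
\pi_{2n}B=\omega^n/t,\qquad\pi_{2n}B^\hT=\omega^n,\qquad\pi_{2n}B^{\mathrm t\T}=\omega^n[1/t].\qedhere
\]
\end{proof}

\begin{example}
For $R=\Sph$ we have $X=\M$, with the presentation $Z=Y=\Spec\pi_0\MUP$. Then $D^j=\mathcal O(Y^j)\ps t$, and the colimit of $\Spf D^\bullet$ is the universal formal group. This agrees with the computation in \cite[Section 6.4]{Gre}.
\end{example}

\subsection{The cyclotomic Frobenius}

For $B\in\mathcal B$, the ring $B^\tC$ has an action of $\T/C_p\cong\T$. It is an equivariant $\THH(R)$-algebra through the cyclotomic Frobenius $\THH(R)\to\THH(R)^\tC$.

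\begin{prop}\label{tate}
If $B\in\mathcal B$ is transversal, then $B^\tC\in\mathcal B$. If $B$ is also periodic, there is a natural isomorphism $P_{B^\tC}\cong(P_B)^\varphi$ of prisms over $X$.
\end{prop}

\begin{proof}
Put $A=B^\hT$. Since $t_1$ is regular, the Gysin sequence gives $\pi_*B^{\mathrm hC_p}=\pi_*A/t_1$ and $\pi_*B^\tC=\pi_*A[1/t]/d_1$. The latter is $v_1$-regular, as in Lemma \ref{twistprism}.

Now let $B$ be periodic. The $\E$-map $A\to(B^\tC)^\hT$ identifies $P_{B^\tC}$ with the $d_1$-adic completion of $P_B[1/t]$, compatibly with $G$, $\phi$ and $h$. The marked point is $t_1$, because the standard character of $\T/C_p$ is the $p$-th power of that of $\T$.

We must compare the maps to $X$. Any $\E$-ring $C$ with a $C_p$-action has a natural $\E$-map
\[
\tau_C:C\to(C^{\otimes p})^\tC\to C^\tC,
\]
formed from the Tate diagonal and the equivariant multiplication map. By \cite[Section IV.2]{NS}, the cyclotomic Frobenius and $\tau_{\THH(R)}$ have the same restriction to $R$. So the structure map of $B^\tC$ is $R\to B\xrightarrow{\tau_B}B^\tC$.

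By naturality, the restriction of $\tau_B$ to $A$ is $A\xrightarrow{\tau_A}A^\tC\to B^\tC$, where $A$ has the trivial action. On the $A$-cohomology of finite complexes, $\tau_A$ is the total power operation followed by the inversion of $z$. The second map substitutes $z=t$. Taking the complex to be a point, we see that $\tau_B$ induces $\Phi_1$ on $\pi_0$. Taking it to be $\mathbf{CP}^m$ for all $m$, we see that $\tau_B$ induces $h|_{z=t}$ on formal groups. This is Construction \ref{twist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
Let $\mathcal B^{\mathrm{tr}}\subseteq\mathcal B$ consist of the transversal objects. Consider the two maps
\begin{equation}\label{two}
\mathrm{can},\ \varphi:\ \varprojlim_{B\in\mathcal B}\pi_{2n}B^\hT\longrightarrow\varprojlim_{B\in\mathcal B^{\mathrm{tr}}}\pi_{2n}(B^\tC)^\hT.
\end{equation}
The first is induced by $B^\hT\to(B^\tC)^\hT$, and the second is evaluation on the objects $B^\tC$. As in Section 4, both functors satisfy faithfully flat descent. By Proposition \ref{trans}, both limits can therefore be computed on the \v Cech nerve of any equivariant eff map from $\THH(R)$ to an even ring.

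We first use $B^\bullet$. This shows that the limits do not change when restricted to periodic objects. By Proposition \ref{tate}, the functor $B\mapsto P_B$ carries the periodic objects of $\mathcal B^{\mathrm{tr}}$ into $X^\varphi_\triangle$, and restriction along it commutes with $\mathrm{can}$ and $\varphi$. By Proposition \ref{cech}, applied to $X_\triangle$ and to $X^\varphi_\triangle$, both restriction maps are equivalences. So the $p$-completed equalizer of \eqref{two} is $\Z_p(n)(X)$.

Next, $R$ is chromatically quasisyntomic in the sense of \cite{HRW}. By \cite[Sections 1.3 and 4.2]{HRW}, there is an eff map of cyclotomic $\E$-rings $\THH(R)\to C^0$ with $C^0$ connective and even, and its \v Cech nerve $C^\bullet$ satisfies
\[
\gr^n_{\mathrm{mot}}\TC(R)^\wedge_p\simeq\Tot\fib\Big(\pi_{2n}\big((C^\bullet)^\hT\big)^\wedge_p\xrightarrow{\ \varphi-\mathrm{can}\ }\pi_{2n}\big((C^\bullet)^{\mathrm t\T}\big)^\wedge_p\Big)[2n].
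\]
For bounded below $C$ we have $(C^{\mathrm t\T})^\wedge_p\simeq(C^\tC)^\hT$ by \cite[Lemma II.4.2]{NS}. The cyclotomic Frobenius $C^\bullet\to(C^\bullet)^\tC$ is a map of cosimplicial objects of $\mathcal B$. So evaluating \eqref{two} on $C^\bullet$ and completing at $p$ gives exactly the two maps in this formula.
\end{proof}

\subsection{Reduction to height one}

\begin{proof}[Proof of Theorem \ref{TC}]
The map of comodule algebras is the same as a map $f:X_{R'}\to X_R$ over $\M$. By Theorems \ref{TA} and \ref{TB}, it suffices to show that $f$ is a Frobenius map.

We must prove that $f(x/z)=f(x)/z$. The universal case is over $A_{[p]}$, where $A=\pi_0(R'\otimes\MUP)$. Since $X_R$ is affine over $\M$, an equality of its points can be checked after an injective ring map. The map $A_{[p]}\to A[1/v_1]_{[p]}$ is injective, as one sees on $z$-adic graded rings. So we may assume that $p$ is nilpotent and $v_1$ is invertible on the base. After a faithfully flat extension, the formal group is then multiplicative, and $x$ lifts to $\Spec\KU_0R'$.

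The projections $\Spec\KU_0R\to X_R$ and $\Spec\KU_0R'\to X_{R'}$ are Frobenius maps. It is therefore enough that $\KU_0R\to\KU_0R'$ commutes with $\phi$; on both sides $h$ is the isogeny $[p]$ coming from $\KU$. Here $\phi$ takes values in the invariants of $(\KU_0R)^\wedge_p\otimes_{\Z_p}\Z_p[\zeta_p]$, which form the ring $(\KU_0R)^\wedge_p$. It is the operation $a\mapsto a^p+p\theta(a)$ \cite{Hop}, and the same holds for $R'$. Our map commutes with this operation by assumption.
\end{proof}

\begin{thebibliography}{HRW}

\bibitem[AHS]{AHS} M.~Ando, M.~J.~Hopkins and N.~P.~Strickland, \textit{The sigma orientation is an $H_\infty$ map}, Amer. J. Math. 126 (2004).

\bibitem[AKN]{AKN} B.~Antieau, A.~Krause and T.~Nikolaus, \textit{Prismatic cohomology relative to $\delta$-rings}, arXiv:2310.12770.

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \textit{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

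\bibitem[BS]{BS} B.~Bhatt and P.~Scholze, \textit{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[BJ]{BJ} T.~Bisson and A.~Joyal, \textit{The Dyer--Lashof algebra in bordism}, C. R. Math. Rep. Acad. Sci. Canada 17 (1995).

\bibitem[Cra]{Cra} P.~Cranford, \textit{Generalized Thom spectra, conjugate stacks, and truncated Brown--Peterson spectra}, arXiv:2610.18754.

\bibitem[Dev]{Dev} S.~Devalapurkar, \textit{Spherochromatism in representation theory and arithmetic geometry}, PhD thesis, Harvard University, 2025.

\bibitem[DM]{DM} S.~Devalapurkar and M.~Misterka, \textit{Generalized $n$-series and de Rham complexes}, preprint, 2023.

\bibitem[Gre]{Gre} R.~Gregoric, \textit{Even periodization of spectral stacks}, arXiv:2504.16410.

\bibitem[HRW]{HRW} J.~Hahn, A.~Raksit and D.~Wilson, \textit{A motivic filtration on the topological cyclic homology of commutative ring spectra}, arXiv:2206.11208.

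\bibitem[HW]{HW} J.~Hahn and D.~Wilson, \textit{Redshift and multiplication for truncated Brown--Peterson spectra}, Ann. of Math. 196 (2022).

\bibitem[Hop]{Hop} M.~J.~Hopkins, \textit{$K(1)$-local $E_\infty$-ring spectra}, in Topological Modular Forms, Math. Surveys Monogr. 201, Amer. Math. Soc., 2014.

\bibitem[Lub]{Lub} J.~Lubin, \textit{Finite subgroups and isogenies of one-parameter formal Lie groups}, Ann. of Math. 85 (1967).

\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze, \textit{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Pri]{Pri} J.~P.~Pridham, \textit{On $q$-de Rham cohomology via $\Lambda$-rings}, Math. Ann. 375 (2019).

\bibitem[Qu1]{Qui70} D.~Quillen, \textit{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. 17, Amer. Math. Soc., 1970.

\bibitem[Qu2]{Qui71} D.~Quillen, \textit{Elementary proofs of some results of cobordism theory using Steenrod operations}, Adv. Math. 7 (1971).

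\bibitem[RW]{RW} D.~C.~Ravenel and W.~S.~Wilson, \textit{The Hopf ring for complex cobordism}, J. Pure Appl. Algebra 9 (1977).

\bibitem[Rez]{Rezk} C.~Rezk, \textit{The congruence criterion for power operations in Morava $E$-theory}, Homology Homotopy Appl. 11 (2009).

\bibitem[Wag]{Wag} F.~Wagner, \textit{$q$-de Rham cohomology and topological Hochschild homology over $\mathrm{ku}$}, arXiv:2510.06057.

\bibitem[Wil]{Wil} W.~S.~Wilson, \textit{The $\Omega$-spectrum for Brown--Peterson cohomology. I}, Comment. Math. Helv. 48 (1973).

\end{thebibliography}

\end{document}
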